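\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{Finite time blow-up of 3-D axisymmetric Navier-Stokes flows without swirl and without force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Axisymmetric flows without swirl form the classical family of large global solutions of the 3-D Navier-Stokes equations. We show that they can blow up in finite time, with no external force, in an unbounded domain with $C^\infty$ no-slip boundary. The initial velocity is smooth and compactly supported. As a consequence, for the inhomogeneous Navier-Stokes equations in $\R^3$, one fixed swirl-free initial velocity produces arbitrarily large enstrophy in a fixed time when the initial density ranges over smooth functions bounded below by one.
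\end{abstract}

\noindent{\sl Keywords:} Inhomogeneous Navier-Stokes equations, axisymmetric flows without swirl, blow-up, homogenization

\noindent{\sl AMS Subject Classification:} 35Q30, 76D05, 35B44

\section{Introduction}

This paper is about large solutions of the incompressible inhomogeneous Navier-Stokes system in a domain $\Omega\subset\R^3$:
\begin{equation}\label{INS}
\left\{\begin{array}{l}
\p_t\rho+u\cdot\na\rho=0,\\
\rho(\p_tu+u\cdot\na u)-\nu\Delta u+\na\pi=0,\\
\operatorname{div}u=0,\qquad u|_{\p\Omega}=0,\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $\pi$. For $\rho_0\equiv1$ this is the classical system $(NS)$. The change $u\mapsto\nu^{-1}u(t/\nu,x)$ reduces any viscosity to $\nu=1$. The system is also invariant under
\begin{equation}\label{scaling}
(\rho,u)\longmapsto\bigl(\rho(l^2t,lx),\ l\,u(l^2t,lx)\bigr),\qquad \Omega\longmapsto l^{-1}\Omega .
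\end{equation}

Local strong solutions of \eqref{INS} go back to Ladyzhenskaya and Solonnikov \cite{LS}. They are global for small critical data, see \cite{D,HSWZZ}. For $(NS)$, the local theory requires nothing of the domain (Sohr \cite{So}, Monniaux \cite{Mo}).

For large data, global regularity is known when the flow has a special geometry. Chemin and Gallagher \cite{CG} treated flows that vary slowly in one direction. Chemin, Gallagher and Paicu \cite{CGP} reached ill-prepared analytic data, which describe fast and almost parallel flows. P. Zhang and Z. Zhang \cite{ZZ}, whose paper is our starting point, solved \eqref{INS} in $\R^3$ for analytic data
$$\bigl(1+\varepsilon^\beta a_0,\ (\varepsilon^{1-\alpha}v_0^{\rm h},\varepsilon^{-\alpha}v_0^3)\bigr)(x_{\rm h},\varepsilon x_3),\qquad 0<\alpha<1/3,\quad\beta>2\alpha .$$
Behind these works lies a general question: which geometric structures rule out singularities, and do they still do so in an inhomogeneous environment?

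The oldest such structure is axial symmetry without swirl, that is, $u=u^r(t,r,z)e_r+u^z(t,r,z)e_z$. We call these fields \emph{symmetric}. Ladyzhenskaya \cite{La} and Ukhovskii and Yudovich \cite{UY} proved that symmetric solutions of $(NS)$ in $\R^3$ are global, whatever their size. With the no-slip condition, the same is true in axisymmetric domains at a positive distance from the axis \cite{La}. Domains that touch the axis have been studied under slip conditions in \cite{Z,LPYZZZ,LYZ}. For variable density, Abidi and Zhang \cite{AZ} obtained global symmetric solutions when $(\rho_0^{-1}-1)/r$ is small.

Singularities of $(NS)$ in $\R^3$ have recently been constructed with a smooth force by OpenAI \cite{O}, see also Lei and Ren \cite{LR}. An unforced example has been announced by Alp\"oge and Buckmaster \cite{AB}. By \cite{La,UY}, no such example can be symmetric. We do not use these constructions.

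Our main result is that the symmetry no longer prevents blow-up once the fluid adheres to walls.

\begin{thm}\label{thm1}
There exist an axisymmetric domain $\Omega\subset\R^3$ with $C^\infty$ boundary, whose closure does not meet the axis, and a symmetric solenoidal field $u_0\in C_c^\infty(\Omega)$, with the following property. The strong solution of \eqref{INS} with $\rho_0\equiv1$ has a finite lifespan $T^*$. It is symmetric, it satisfies $\|u(t)\|_{H^1}\ge c(T^*-t)^{-1/4}$ near $T^*$, and
\begin{equation}\label{unb}
\sup\{|u(t,x)|:\ t<T^*,\ x\in\Omega,\ r<\varrho\}=\infty\qquad\text{for every }\varrho>0 .
\end{equation}
The same conclusions hold in a second axisymmetric domain, contained in $\{0<z<C\sqrt r\}$, whose boundary is smooth off the plane $\{z=0\}$. In that domain $u$ becomes unbounded in every neighborhood of the origin.
\end{thm}

Walls can be imitated by heavy fluid. This gives the following result in the whole space.

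\begin{thm}\label{thm2}
There exist a symmetric solenoidal field $u_0\in C_c^\infty(\R^3)$ and $T_0>0$ with the following property. For every $K_0>0$ there is an axisymmetric density $\rho_0\ge1$, with $\rho_0-1\in C_c^\infty(\R^3)$ and $\rho_0=1$ on the support of $u_0$, such that \eqref{INS} has no smooth finite energy solution on $[0,T_0]\times\R^3$ with $\sup_t\|\na u(t)\|_{L^2}\le K_0$.
\end{thm}

\begin{rmk}
Both domains in Theorem \ref{thm1} are unbounded, and their geometry is not uniform. In the first one the singularity forms at spatial infinity. The proof also gives bounded smooth domains $\Omega_N$ in which the same $u_0$ generates global solutions whose enstrophy on $[0,T_0]$ is unbounded as $N\to\infty$. In Theorem \ref{thm2}, the upper bound of $\rho_0$ depends on $K_0$. We do not prove symmetric blow-up in a bounded domain, or in $\R^3$ with a fixed bounded density.
\end{rmk}

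The domain is a chain of stages of sizes $\theta^n$, and stage $n$ acts on the time scale $\theta^{2n}$. Three difficulties have to be overcome.
\begin{itemize}
\item Each stage must release its energy much faster than it received it. We store the energy in a fast parallel flow along thin permeable screens, grouped in oblique stripes. Above a threshold speed, a cross-flow grows from a tiny seed and suddenly pushes the fluid into the screens. The use of a delayed instability to obtain an abrupt transfer is due to Tao \cite{Tao}, who applied it to an averaged equation. Our leading order dynamics resembles the Obukhov model, see \cite{Pa}. The coupling of the two flow directions is reminiscent of the effect described in \cite{FSS}.
\item The resulting pressure pulse is too weak to trigger the next stage. We amplify it by means of the pressure singularity of a Stokes flow at the edge of a slit.
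\item The earlier stages carry far more energy than the active one, and they are not known accurately. We separate consecutive stages by junctions located very far from the axis. In the limit, each stage solves a closed two-dimensional problem, for which the energy equality is automatic. This step is the reason why $\Omega$ is unbounded.
\end{itemize}

We finish with some notation. An axisymmetric set is identified with its section in the half-plane $\{r>0\}$. Except in Sections \ref{s4} and \ref{s7}, norms and scalar products $(\cdot,\cdot)$ of velocity fields use the measure $r\,dr\,dz$, and $\na u$ is the full three-dimensional gradient. A symmetric solenoidal field is written $r^{-1}\na^\perp\psi$, where $\na^\perp=(\p_z,-\p_r)$. The mean of a function $v$ on $\T=\R/\mathbb Z$ is $\bar v$.

\section{Structure of the proof}

\subsection{The functional setting}
Let $V$ be the closure in $H^1$ of the solenoidal fields in $C_c^\infty(\Omega)$. Let $A$ be the Stokes operator, $\mathbb P$ the Leray projector, and $B=1+A$. We extend fields by zero outside $\Omega$. The planar Ladyzhenskaya inequality, applied to $r^{1/2}w$, gives for symmetric $w$
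\begin{equation}\label{lady}
\|w\|_{L^4(r>\varrho)}^2\le C\varrho^{-1/2}\|w\|_{L^2}\|w\|_{H^1}\qquad(\varrho\ge1).
\end{equation}
Likewise, interpolation and the embedding $H^{1/2}(\R^2)\subset L^4$ give $\|w\|_{L^4(r>\varrho)}\le C_\varrho\|B^{1/4}w\|_{L^2}$ for every $\varrho>0$.

\begin{lem}\label{local}
In any domain, $u_0\in V$ generates a unique maximal solution $u\in C([0,T^*[;V)$ of $(NS)$, which satisfies the energy equality. If $T^*<\infty$, then $\|u(t)\|_{H^1}\ge c(T^*-t)^{-1/4}$ near $T^*$. If $\Omega$ is axisymmetric and $u_0$ is symmetric, then $u$ is symmetric, and $T^*<\infty$ implies \eqref{unb}.
\end{lem}

\begin{proof}
The first part is the Fujita-Kato scheme of \cite{So,Mo}. By interpolation $D(B^{1/4})\subset L^3$, so
$$\|B^{-1/4}\mathbb P(u\cdot\na w)\|_{L^2}\le C\|u\|_{H^1}\|w\|_{H^1}.$$
The Duhamel map is therefore a contraction in $C([0,T];V)$ for $T=c(1+\|u_0\|_{H^1})^{-4}$. The symmetry follows from uniqueness.

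Suppose that $u$ is bounded on $\{r<\varrho\}$. Testing the equation with $B^{1/2}u$ gives
$$\frac12\frac d{dt}\|B^{1/4}u\|^2+\nu\|B^{3/4}u\|^2\le C\|u\|_{H^1}^2+C\|B^{1/4}u\|\,\|\na u\|\,\|B^{3/4}u\|,$$
with $L^2$ norms. By Gronwall's lemma and interpolation, $u\in L^4(0,T^*;V)$. This contradicts the lower bound on $\|u(t)\|_{H^1}$.
\end{proof}

\subsection{Reduction to a one-dimensional system}
Fix $a=10^{-4}$, $\de=a/100$ and $\lambda=a/5$. Section \ref{s4} provides a positive definite symmetric $2\times2$ matrix $R$, a multiple of the resistance matrix of a Stokes junction, such that
\begin{equation}\label{R}
R_{22}-\frac{R_{12}^2}{R_{11}}=\frac12,\qquad g:=\frac{|R_{12}|}{R_{11}}\ge\frac{10^3}{\lambda\de}.
\end{equation}
Next let $\theta$ be small, and put
$$\ga=e^{-\theta^{-2}/100},\qquad h=\ga^5,\qquad k=1+\ga^4,\qquad T_0=\theta^{-2},\qquad \p=\p_t+\ga .$$
Let $m\in C^\infty(\T)$ be even, nonnegative and supported in $[-h/2,h/2]$, with $\bar m=1$. Set $\sigma=\ga^4+m$.

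One stage is described by the following system for $i(t),j(t),c(t)$ and $H(t,z)$, $z\in\T$:
\begin{equation}\label{model}
\left\{\begin{array}{l}
(\p+\ga^4)H+c\,\p_zH=mv,\qquad 4\p c+kc=D,\\
\p i+\ka_1i+G=f,\qquad \p j+\ka_2j-G=\tilde f,
\end{array}\right.
\end{equation}
where
$$M=\bar H,\quad P=i-j-c+M,\quad v=P-H,\quad D=\overline{\sigma v},\quad G=\p(i-j)+\tfrac12D .$$
Here $i$ is the incoming flux and $j$ the outgoing flux. The velocity along the screens is $v$, the cross-flow is $c$, and the drag is $D$. It follows from \eqref{model} that
\begin{equation}\label{veq}
\bar v+c=i-j,\qquad D=\p M+\ga^4P,\qquad \p v+c\p_zv+\sigma v=\p\bar v+D .
\end{equation}
Along the characteristics, \eqref{model} is a locally Lipschitz ordinary differential equation in $C(\T)\times\R^4$. For $f,\tilde f\in L^2$ its solution is global, by \eqref{energy} below. It depends continuously on the primitives of $f,\tilde f$ in the uniform norm.

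The \emph{$n$-th clock} is the time variable $t/\theta^{2n}$. For $T\le T_0$, the $L^2$ norm on $(0,T)$ measured in that clock is
$$\|F\|_n=\theta^{-n}\|F\|_{L^2(0,T)} .$$
Let $I_n,J_n$, $n\ge0$, be continuous functions on $[0,T_0]$. We denote by $(i_n,j_n,c_n,H_n)$ the solution of \eqref{model} in the $n$-th clock with
\begin{equation}\label{inputs}
\ka_1=\theta^2R_{22},\quad\ka_2=\theta^{-1}R_{11},\quad f=-\theta R_{12}J_{n-1},\quad\tilde f=-R_{12}I_{n+1},
\end{equation}
and zero initial data. For $n=0$ we take instead $\ka_1=f=0$ and the initial data $H=j=0$, $c=\ga^4$, $P=2$.

We say that the family $(I_n,J_n)$ is \emph{admissible up to $N$} if, for all $n\le N$ and all $T\le T_0$,
\begin{gather}
\|I_{n+1}\|_n\le\frac{|R_{12}|}{\theta R_{22}}\|J_n\|_n+\theta^3,\label{adm1}\\
\|I_n-i_n\|_n+\|J_n-j_n\|_n\le\theta^3\quad\text{if }n=0\text{ or }\|J_{n-1}\|_{n-1}\le1 .\label{adm2}
\end{gather}
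The proof rests on two propositions, established in Sections \ref{s3} and \ref{s6} respectively.

\begin{prop}\label{cascade}
If $\theta$ is small enough, every family admissible up to $N$ satisfies $\sup_{[0,T_0]}|I_n|\ge1/4$ for all $n\le N$.
\end{prop}

\begin{prop}\label{real}
Let $\theta$ be small. For each of the two geometries in Theorem \ref{thm1}, there exist $\nu,c_0>0$, a domain $\Omega$ and a symmetric solenoidal $u_0\in C_c^\infty(\Omega)$ with the following property. If the solution of $(NS)$ exists on $[0,T_0]$, then it defines a family $(I_n,J_n)$, admissible up to every $N$, such that
\begin{equation}\label{lower}
\|\na u(t)\|_{L^2}^2\ge c_0\theta^{-n}I_n(t)^2 .
\end{equation}
There are also bounded smooth axisymmetric domains $\Omega_N$, at a positive distance from the axis, in which the same $u_0$ gives a family admissible up to $N$ and satisfying \eqref{lower}.
\end{prop}

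\subsection{Proof of Theorem \ref{thm1}}
Suppose that $T^*>T_0$. The two propositions give $\sup_{[0,T_0]}\|\na u\|_{L^2}^2\ge c_0\theta^{-n}/16$ for every $n$. This is impossible for $u\in C([0,T_0];V)$. Hence $T^*\le T_0$, and Lemma \ref{local} gives the other assertions. \qed

\section{The cascade in the reduced system}\label{s3}

In this section, $C$ depends only on $a$ and $R$, and $o(1)$ refers to $\theta\to0$, uniformly in $n$. The system \eqref{model} is invariant under the change of sign of all unknowns and sources, combined with $z\to-z$. Multiplying $I_n$ and $J_n$ by $(-1)^n$ if necessary, we may thus assume that $R_{12}=-gR_{11}$.

\subsection{Energy estimates}
Set
$$\mathcal E=\tfrac12(i^2+j^2)+\tfrac14\bigl(\overline{v^2}+(\bar v+2c)^2+2c^2\bigr).$$
We multiply the last equation of \eqref{veq} by $v/2$, and the equations for $c,i,j$ by $c/2,i,j$. This gives
\begin{equation}\label{energy}
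\dot{\mathcal E}+2\ga\mathcal E+\ka_1i^2+\ka_2j^2+\tfrac12\bigl(\overline{\sigma v^2}+kc^2\bigr)=fi+\tilde fj .
\end{equation}
Note that $D^2\le k\,\overline{\sigma v^2}$. Eliminating $\p i$ in \eqref{model}, we also get
\begin{equation}\label{jeq}
G=\tfrac12(f-\ka_1i)-\tfrac12\p j+\tfrac14D,\qquad
\tfrac32\p j+\ka_2j=\tfrac12(f-\ka_1i)+\tfrac14D+\tilde f .
\end{equation}

\begin{lem}\label{crude}
Let $n=0$ or $\|J_{n-1}\|_{n-1}\le\theta^{3/4}$. Write $\|\cdot\|=\|\cdot\|_n$ and omit the index $n$. Then
$$\|i\|+\|c\|\le C\theta^{-5/4},\qquad\|f\|+\ka_1\|i\|+\|j\|\le C\theta^{3/4},\qquad\sup|j|\le C\theta^{1/4}.$$
If in addition $\|i\|\le C/\theta$, which always holds for $n=0$, then $\|J_n\|\le\theta^{3/4}$.
\end{lem}

\begin{proof}
We have $\|f\|=|R_{12}|\,\|J_{n-1}\|_{n-1}\le C\theta^{3/4}$. Let $\beta=1-R_{12}^2/(R_{11}R_{22})>0$. By \eqref{adm1} and \eqref{adm2},
$$\|\tilde f\|\le(1-\beta)\ka_2\|j\|+C\theta^2.$$
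So the last term in \eqref{energy} can be absorbed, and
$$\sup\mathcal E+\ka_1\|i\|^2+\|c\|^2+\|D\|^2\le C(1+\|f\|\,\|i\|).$$
For $n\ge1$ this gives $\|i\|\le C\theta^{-5/4}$ and $\|c\|+\|D\|\le C\theta^{-1/4}$. For $n=0$ it gives $\mathcal E+\|c\|+\|D\|\le C$, hence $\|i\|\le C/\theta$.

The second equation of \eqref{jeq} now yields
$$\|j\|\le C\theta(1+\|D\|),\qquad \sup|j|\le C\theta^{1/2}(1+\|D\|).$$
Finally, if $\|i\|\le C/\theta$, then $\|D\|\le C\theta^{-1/8}$ and $\|j\|\le C\theta^{7/8}$. We conclude with \eqref{adm2}.
\end{proof}

\subsection{The drag of the screens}
From now on $s$ is the time variable of the stage under study. With $F(s,s')=\int_s^{s'}\overline{mv}$, the equation for $c$ reads
\begin{equation}\label{ceq}
4\bigl(c(s')-c(s)\bigr)=F(s,s')+\int_s^{s'}\bigl(\ga^4\bar v-(k+4\ga)c\bigr).
\end{equation}
Let $s_*$ be the first time at which $|c|=\ga^3$, or the end of the time interval if there is none. An integral from $s_*$ to $s$ is understood to be zero when $s<s_*$.

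\begin{lem}\label{screen}
Assume that $|P|\le4$.
\begin{itemize}
\item[(i)] We have $|M(s)|\le4\bigl(4\ga^2+\int_{s_*}^s|c|\bigr)$. In $L^2(0,s_*)$, $\|M\|+\|c\|\le C\ga^{1/2}(1+\|P\|)$.
\item[(ii)] If $-2\de\le P\le p$ on $[0,s']$, with $0\le p\le4$, then
$$|F(s,s')|\le(p+3\de)\int_s^{s'}|c|+Ch(1+s'-s).$$
\item[(iii)] Let $s_1\le s\le s'$. Assume that $|H(s_1,\cdot)|\le5\de$, that $0<c\le6/g$ on $[s_1,s']$, and that $\int_{s_1}^{s'}c\le1/2$. If $P\ge p\ge0$ on $[s,s']$, then
$$F(s,s')\ge(p-6\de)\int_s^{s'}c-Ch(1+s'-s).$$
\end{itemize}
\end{lem}

\begin{proof}
Let $X(s)=\int_0^sc$. Along the particle $z=z_0+X(s)$, we have
\begin{equation}\label{part}
\dot H+(\ga+\ga^4)H=m(z_0+X)(P-H),\qquad H|_{s=0}=0 .
\end{equation}
The particles that meet the support of $m$ during $[s,s']$ form a set of measure at most $h+\int_s^{s'}|c|$.

(i) By \eqref{part}, $M(s)=\int_0^sK(s,\tau)P(\tau)\,d\tau$ with $0\le K\le e^{-\ga(s-\tau)}$. When $P\equiv1$, the value of $H$ on a particle is at most $e^{-\ga(s-\tau)}$, where $\tau$ is the time of its last visit to the support of $m$. Cutting the past into intervals of length $1/\ga$, we get
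$$\int_0^sK(s,\tau)\,d\tau\le\sum_{q\ge0}e^{-q}(h+\ga^2)+\int_{s_*}^s|c|\le4\ga^2+\int_{s_*}^s|c| .$$
This is the pointwise bound. Schur's test gives $\|M\|\le2\ga^{1/2}\|P\|$ on $(0,s_*)$. The bound on $c$ follows from
$$(4\p+k)(c-M/4)=\ga^4P-kM/4.$$

For (ii) and (iii), we may assume $s'-s\le1$ by subdivision. By \eqref{part}, a particle that meets the support of $m$ contributes $H(s')-H(s)+O(\ga)$ to $F$. The other particles contribute nothing.

Under the hypothesis of (ii), $H$ takes its values in $[-2\de,p]$, and the claim follows.

Under the hypotheses of (iii), the particles that cross the whole support during $[s,s']$ have measure between $\int c-h$ and $\int c$. The other contributing particles have measure at most $2h$. A crossing particle has not met the support during $[s_1,s[$, so $|H(s)|\le5\de$ on it. Moreover $\int_s^{s'}m(z_0+X)\ge g/6$ along it. Hence
$$H(s')-H(s)\ge e^{-2\ga}(1-e^{-g/6})p-5\de,$$
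and its contribution is at least $p-6\de$.
\end{proof}

\subsection{Proof of Proposition \ref{cascade}}
We call a continuous function $y$ on $[0,S]$ a \emph{ramp} if $|y|\le3=y(S)$, $\int_0^Sy^2\le9/\lambda$, and
\begin{equation}\label{ramp}
(1-\de)e^{\lambda(s'-s)}\le\frac{y(s')}{y(s)}\le(1+\de)e^{s'-s}
\end{equation}
whenever $s\le s'\le S$ and $s$ is not earlier than the first time at which $|y|=\de$. We prove the following statement by induction.

\smallskip
\noindent$(\mathcal H_n)$ \emph{There is $T_n\le T_0$, with $T_n\le T_{n-1}$ if $n\ge1$, such that on $[0,T_n]$ the function $y_n=gc_n/2$ is a ramp in the $n$-th clock, $\|J_n\|_n\le\theta^{3/4}$, and $\sup|I_n|\ge1/4$.}
\smallskip

Assume $(\mathcal H_{n-1})$. We omit the index $n$, and write the index $n-1$ as a minus sign. Lemma \ref{crude} applies to both stages on $[0,T_{n-1}]$.

In the $n$-th clock, let $\bar s$ correspond to $T_{n-1}$. Let $s_0,s_2,s_3$ be the first times at which $y_-$ equals $3\de$, $1-a$ and $1+a$. By \eqref{ramp},
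$$\bar s-s_0\le C\theta^{-2},\qquad s_3-s_2\le11\theta^{-2}.$$
The case $n=0$ is treated at the same time, by setting $y_-\equiv2$, $\bar s=\theta^{-2}$ and $s_0=s_2=s_3=0$.

Let $[0,S]\subset[0,\bar s]$ be the largest interval on which
\begin{equation}\label{boot}
|P-y_-|\le\de,\qquad|y|\le3,\qquad\int_{s_*}^s|c|\le\de/50 .
\end{equation}
All the estimates below take place on $[0,S]$. There $|M|\le\de/10$, by Lemma \ref{screen}(i). Using \eqref{ramp} for $y_-$, we also have
\begin{equation}\label{table}
\begin{aligned}
&P\ge-2\de\ \text{ throughout},\qquad P\ge\de\ \text{ after }s_0,\\
&P\ge1+a-3\de\ \text{ after }s_3,\qquad P\ge2-\de\ \text{ after }\bar s-\theta^{-2}/3 .
\end{aligned}
\end{equation}
For $n\ge1$, we have in addition $P\le1-a+\de$ before $s_2$, $P\le1+a+\de$ before $s_3$, and $|P|\le5\de$ before $s_0+\theta^{-2}/10$.

\smallskip
\noindent{\bf Step 1.} The instability is delayed.

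Let $n\ge1$. On an interval $[s,s']$ where $c$ keeps its sign, \eqref{ceq} and Lemma \ref{screen}(ii) give
\begin{equation}\label{up}
4\bigl(|c(s')|-|c(s)|\bigr)\le\int_s^{s'}\bigl((p+3\de-1)|c|+C\ga^4\bigr)+Ch .
\end{equation}
Before $s_2$, the coefficient of $|c|$ is at most $-a/2$. Starting from the last time at which $|c|$ equals a large multiple of $\ga^4$, we find $|c|\le C\ga^4$ on $[0,s_2]$.

On $[s_2,s_3]$ the coefficient is at most $2a$. Gronwall's lemma gives
$$|c|\le C\theta^{-2}\ga^4e^{6a\theta^{-2}}\le\ga^3/2.$$
So $|c|$ cannot reach $\ga^3$ before $s_3$. This is also true for $n=0$.

\smallskip
\noindent{\bf Step 2.} The flow follows the previous stage.

By Lemmas \ref{crude} and \ref{screen}(i), $\|M\|+\|c\|=O(\ga^{1/3})$ on $(0,s_*)$. By Step 1, the rest of $[0,S]$ has length at most $C\theta^{-2}$. Hence $\theta\|M\|\le C$.

Put $Q=2i-j+M/2$. From \eqref{model} and \eqref{veq},
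\begin{equation}\label{Q}
\p Q+\ka_1i=f-\tfrac12\ga^4P,\qquad P=\tfrac12Q+\tfrac34M-c-\tfrac12j .
\end{equation}
If $n=0$, this gives $Q=4+o(1)$.

If $n\ge1$, we write \eqref{Q} in the previous clock $t=\theta^2s$. The source becomes $-\theta^{-1}R_{12}J_-$. The equation for $j_-$ gives
$$-\theta^{-1}R_{12}\,j_-=g(G_--\p j_-)+\frac{R_{12}^2}{R_{11}}I .$$
We insert \eqref{jeq}, together with $D_-/4=\dot c_-+c_-/4+O(\ga)c_-$, and we use \eqref{R}. The function $Z=Q-gc_-+\frac32gj_-$ then satisfies
$$\frac{dZ}{dt}+\frac Z4=\frac M8+e,\qquad Z(0)=O(\ga^4),$$
where
\begin{align*}
|e|\le{}&C\bigl(|j|+|j_-|+|f_--\ka_{1,-}i_-|+\theta^{-1}|J_--j_-|+|I-i|\bigr)\\
&+C\ga\theta^{-2}\bigl(|i|+|c|+|M|+|c_-|\bigr).
\end{align*}
By Lemma \ref{crude} and \eqref{adm2}, $\|e\|_{n-1}=o(1)$. Therefore
$$|Z|\le\tfrac12\sup|M|+o(1),\qquad\|Z\|_{n-1}\le C.$$
Moreover,
$$P-y_-=\tfrac12Z+\tfrac34M-c-\tfrac12j-\tfrac34gj_-,\qquad
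i-y_-=\tfrac12Z-\tfrac14M+\tfrac12j-\tfrac34gj_- .$$

For every $n\ge0$ we conclude that
\begin{equation}\label{improve}
|P-y_-|\le\frac\de{10}+\frac6g+o(1)<\de,\qquad\|i\|\le\frac C\theta .
\end{equation}
Together with Step 1, this shows that $S>s_3$.

\smallskip
\noindent{\bf Step 3.} The cross-flow becomes positive and stays so.

Let $b=\ga^4\de/10$. We claim that there is $s_1\in[s_0,s_2]$ with $c(s_1)\ge b$ and $|H(s_1,\cdot)|\le5\de$. For $n=0$ we take $s_1=0$.

For $n\ge1$, we have $\de\le P\le5\de$ and $\bar v\ge\de/2$ on $[s_0,s_0+\theta^{-2}/10]$. If $c<b$ on this whole interval, then \eqref{ceq} and Lemma \ref{screen}(ii) show that $4c$ increases by at least $\ga^4\de\theta^{-2}/40$ across it. This contradicts $|c|\le C\ga^4$. So $c\ge b$ at some time $s_1$ of the interval, and the bound on $H$ follows from \eqref{part}.

As long as $c>0$, Lemma \ref{screen}(iii) applies after $s_1$, because $\int_{s_1}^S|c|\le C\ga^3\theta^{-2}+\de/50$. If $P\ge p\ge\de$ on $[s,s']$, it gives
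\begin{equation}\label{down}
4\bigl(c(s')-c(s)\bigr)\ge\int_s^{s'}\bigl((p-1-7\de)c+\tfrac13\de\ga^4\bigr)-Ch .
\end{equation}
The integrand is positive when $0<c\le b$, and $h=o(b)$. Hence $c\ge b/2$ on $[s_1,S]$.

\smallskip
\noindent{\bf Step 4.} The burst.

After $s_3$, \eqref{table} and \eqref{down} give
$$c(s')\ge(1-\de)c(s)+\lambda\int_s^{s'}c .$$
This implies the lower bound in \eqref{ramp}. After $s_*$, the upper bound follows from \eqref{up} with $p=3+\de$, which is valid for $n=0$ as well. In particular $\int_{s_*}^Sc\le7/(g\lambda)<\de/50$.

If $S=\bar s$, then \eqref{down} gives a growth rate of at least $1/5$ on the final interval of length $\theta^{-2}/3$. We would obtain $c(S)\ge\frac b4\ga^{-20/3}$, which contradicts $|y|\le3$.

Thus $S<\bar s$, and the only condition in \eqref{boot} that can be saturated is the second one. So $y(S)=3$. The bound on $\int y^2$ follows from the exponential growth after $s_*$ and from Step 2. Hence $y$ is a ramp.

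Let $T_n$ be the time corresponding to $S$. Lemma \ref{crude} and \eqref{improve} give $\|J_n\|\le\theta^{3/4}$. Finally, $i\ge1/2$ on $[s_3,S]$, an interval of length at least one. By \eqref{adm2}, $\sup|I_n|\ge1/4$. This proves $(\mathcal H_n)$. \qed

\section{Amplification of the pressure by a Stokes junction}\label{s4}

This section is planar and uses Lebesgue measure. A \emph{junction} is a smooth simply connected domain $\cT\subset\R^2$ that coincides, outside a disc, with four disjoint sectors. Its boundary components are, in cyclic order, $\Gamma_0,\Gamma_1,\Gamma_0',\Gamma_2$.

Let $\mathcal X$ be the space of functions $\chi$ with $\na^2\chi\in L^2(\cT)$ and $\na\chi=0$ on $\p\cT$, which vanish on $\Gamma_0\cup\Gamma_0'$. Let $q_l(\chi)$ be the value of $\chi$ on $\Gamma_l$, $l=1,2$. Poincar\'e's inequality on circular arcs gives
$$|q_l(\chi)|+\|(1+|x|)^{-1}\na\chi\|_{L^2}\le C\|\na^2\chi\|_{L^2}.$$
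It also allows us to cut off at infinity. So $\mathcal X$ has a dense set of smooth functions that are locally constant near $\p\cT$ and, near infinity, equal to a combination of two fixed functions homogeneous of degree zero.

Let $\chi_l$ minimize $\|\na^2\chi\|_{L^2}$ under the constraints $q_{l'}(\chi)=\de_{ll'}$. The \emph{resistance matrix} $R^\cT_{ll'}=\int\na^2\chi_l:\na^2\chi_{l'}$ is positive definite, and
\begin{equation}\label{res}
\int_\cT\na^2\chi:\na^2\chi_l=\sum_{l'}R^\cT_{ll'}q_{l'}(\chi)\qquad(\chi\in\mathcal X).
\end{equation}

\begin{prop}
The ratio $|R^\cT_{12}|/R^\cT_{11}$ can be made arbitrarily large.
\end{prop}

\begin{proof}
We start from the classical flow through a slit (see \cite{Ha}). On $\cT_0=\mathbb C\setminus\{x\in\R:|x|\ge1\}$, put
$$\phi=\operatorname{Re}\sqrt{1-(x+iy)^2},\qquad U_0=y\na\phi-\phi e_2,\qquad p_0=2\p_y\phi .$$
Since $\phi$ is harmonic, $\Delta U_0=\na p_0$ and $\operatorname{div}U_0=0$. The field $U_0$ vanishes on the walls. Its gradient is $O(|x+iy|^{-2})$ at infinity and $O(\mathrm{dist}^{-1/2})$ at the two edges. Thus $U_0$ minimizes the Dirichlet integral among the fields with the same flux, which has modulus $\pi/2$. On the upper face of the right wall,
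$$\na U_0=0,\qquad p_0=\frac{2x}{\sqrt{x^2-1}} .$$
Fix $x_*\in\,]1,2[$ close to $1$.

We thicken the walls into the wedges $\{|x|\ge1,\ -\ka(|x|-1)\le y\le0\}$, and call $(U_\ka,p_\ka)$ the minimizing flow with the same flux. By density, $\na U_\ka\to\na U_0$ in $L^2$ as $\ka\to0$. By Stokes regularity at a flat boundary, the convergence is smooth near the points $x_*$ and $2$ of the upper face, and pressure differences converge. Fix $\ka$ so that $\|\na U_\ka\|\le2\|\na U_0\|$, $|\na U_\ka|\le1$ at these two points, and
$$p_\ka(x_*)-p_\ka(2)\ge p_0(x_*)-p_0(2)-1 .$$

We now open a mouth of width $2w$ at each of the two points. Below each mouth we dig a right-angled funnel, continued inside the wedge by a duct that is independent of $w$ and ends in a sector. The left wall is $\Gamma_1$, and the wall between the two ducts is $\Gamma_2$.

Let $U$ be the new minimizer with the same flux through the slit and no flux in the ducts. Extend $U_\ka$ by zero, and set $e=U-U_\ka$. Then $\|\na U\|\le\|\na U_\ka\|$, so $R_{11}^\cT$ is bounded by an absolute constant. The field $e$ has zero flux through each mouth, and $\int_{\rm mouths}|e|\le Cw\|\na e\|$ by a trace inequality. For small $w$, integration by parts gives
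$$\|\na e\|^2=-\int\na U_\ka:\na e\le C\int_{\rm mouths}|e|,\qquad\text{so}\qquad\|\na e\|\le Cw .$$

Choose a solenoidal field $\Phi$ that carries a unit flux from one duct to the other through the upper half-plane, with $\|\na\Phi\|\le C/w$ and $\int_{\rm mouths}|\Phi|\le C$. For small $w$, these constants are absolute. Integrating by parts once more,
$$\frac\pi2|R^\cT_{12}|=\Bigl|\int(\na U_\ka+\na e):\na\Phi\Bigr|\ge p_\ka(x_*)-p_\ka(2)-C .$$
The right-hand side tends to infinity as $x_*\to1$. By density, approximating the domain from inside by a smooth junction changes the matrix as little as we wish.
\end{proof}

We fix such a junction, and define $R$ as the positive multiple of $R^\cT$ that satisfies \eqref{R}.

\section{Almost parallel flow in a damped channel}\label{s5}

\subsection{The geometry of one stage}
Let $1\ll\ell\ll W\ll\Lambda$ be integers, and set $r_0=\Lambda^2$ and $\mathsf N=r_0W\Lambda$. Choose smooth nondecreasing functions $\zeta(r)$ and $\mathsf w(r)$ with the following properties.
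\begin{itemize}
\item We have $\zeta=r_0$ for $r\le2r_0$, $r_0\le\zeta\le\sqrt{r_0r}$ on $[2r_0,3r_0]$, and $\zeta=\sqrt{r_0r}$ for $r\ge3r_0$.
\item We have $\mathsf w=W$ for $r\le r_0+\Lambda+W$, $\mathsf w\le\sqrt{r_0r}/100$, and $\mathsf w$ is comparable to $\min(W+(r-r_0-\Lambda)_+,\sqrt{r_0r})$.
\item We have $|\zeta^{(q)}|+|\mathsf w^{(q)}|\le C\mathsf w^{1-q}$ for $q=1,2$.
\end{itemize}
Put $\xi=(z-\zeta)/\mathsf w$. In $\{r\ge r_0\}$, take the three strips
$$2<\xi<3,\qquad 0<\xi<1,\qquad -2<\xi<-1.$$
Join them by the rectangle $\{r_0-W<r<r_0,\ -2<\xi<3\}$. Remove from the middle strip the partition $\{r\ge2r_0,\ 1/3\le\xi\le2/3\}$, and round the corners at unit scale. The resulting domain $\cD$ lies in $\{1/2<z/\sqrt{r_0r}<2\}$.

The domain $\cD$ has four outlets $O_1,\dots,O_4$, numbered from the top. We call $\Gamma_I$ the wall between $O_1$ and $O_2$, and $\Gamma_J$ the wall between $O_3$ and $O_4$. The parts of the three strips with $r_0<r<r_0+\Lambda$ are the \emph{channels}.

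In the middle channel we use the coordinates $x=r-r_0\in\,]0,\Lambda[$ and, after a translation, $z\in\,]0,W[$. Let $\mathsf A$ be the union of the oblique stripes $\{x+z\in[0,\ell/2[\,+\,\ell\mathbb Z\}$ in that channel. Let $\chi_{\mathsf A}$ be a smooth cutoff supported in $\mathsf A$, equal to $1$ at distance at least $1$ from $\p\mathsf A$. We define the friction coefficient
$$\mu=\ga+\sigma(z)\chi_{\mathsf A}.$$

Let $\mathcal V$ be the space of fields $u=r^{-1}\na^\perp\psi\in H_0^1(\cD)$ such that $\psi=0$ on the outer wall and on the partition. Let $r_0WI(u)$ and $r_0WJ(u)$ be the values of $\psi$ on $\Gamma_I$ and $\Gamma_J$. Averaging the flux along the top and bottom channels gives
\begin{equation}\label{flux}
I(u)^2+J(u)^2\le C\mathsf N^{-1}\|u\|_{L^2({\rm channels})}^2 .
\end{equation}

We fix smooth flux carriers $\Psi_I,\Psi_J\in\mathcal V$ that vanish near $\p\cD$, with $(I,J)=(1,0)$ and $(0,1)$ respectively, and such that
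$$|\Psi|+|\na\Psi|\le\frac{Cr_0W}{r\mathsf w}.$$
In the channels, at distance at least $1$ from the walls, we require $i\Psi_I+j\Psi_J$ to equal $(r_0/r)e_r$ times $-i$, $i-j$ and $j$, from top to bottom. Smooth step functions of $\xi$ provide such stream functions in the strips. Outside the channels, the squared $H^1$ norm of each carrier is at most $Cr_0W^2\log\Lambda$.

The carriers and the smooth compactly supported fields span a dense subspace of $\mathcal V$. Indeed, a stream function that vanishes on $\p\cD$ can be cut off at large $r$, by Poincar\'e's inequality across the outlets.

We consider solutions $u\in L^\infty(0,T;L^2)\cap L^2(0,T;\mathcal V)$ of
\begin{equation}\label{dev}
\begin{aligned}
\frac d{dt}(u,\phi)&+\nu(\na u,\na\phi)+(u\cdot\na u+\mu u,\phi)\\
&+\mathsf N\bigl[(\ka_1I(u)-f)I(\phi)+(\ka_2J(u)-\tilde f)J(\phi)\bigr]=0\qquad(\phi\in\mathcal V).
\end{aligned}
\end{equation}
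By \eqref{lady}, $\p_tu\in L^2(0,T;\mathcal V')$. So every such solution satisfies the energy equality.

\subsection{The approximate solution}
Let $\mathsf S$ be a smooth $\ell$-periodic function with $|\mathsf S|\le\ell$ and bounded derivatives. We require that $\mathsf S'(x+z)=-1$ in $\mathsf A$ and $+1$ outside $\mathsf A$, except within distance $1$ of the interfaces. Let $\eta$ be a cutoff for the middle channel, equal to $1$ at distance at least $\ell$ from its boundary, with $|\na^q\eta|\le C\ell^{-q}$.

Given a solution of \eqref{model}, let $\varphi$ be the periodic primitive of $v-\bar v$ with zero mean. We set
\begin{equation}\label{U}
U=i\Psi_I+j\Psi_J+\frac{r_0}r\na^\perp\bigl(c\,\eta\,\mathsf S(x+z)+\chi_{\mathsf A}\varphi\bigr).
\end{equation}
For the initial data of stage $0$, the field $U(0)$ is smooth and $\|U(0)\|_{L^2}^2\le C\mathsf N$ with an absolute constant. For the other stages, $U(0)=0$.

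\begin{prop}\label{device}
The parameters $\ell,W,\Lambda,\nu$ can be chosen, depending only on $\theta$ and $R$, so that the following holds for both types of stage and for every $T$. If $\|f\|+\|\tilde f\|\le\theta^{-2}$ in $L^2(0,T)$, then every solution of \eqref{dev} with initial value $U(0)$ satisfies
$$\|I(u)-i\|_{L^2(0,T)}+\|J(u)-j\|_{L^2(0,T)}\le\theta^3/2 .$$
\end{prop}

\begin{proof}
Below, $C_\theta$ is independent of $T,\ell,W,\Lambda,\nu$. Put
\begin{align*}
\omega&=|i|+|j|+|c|+\|v\|_{C^1},\\
\omega_1&=\omega+|\dot i|+|\dot j|+|\dot c|+\|\p_tv\|_{L^\infty}+|f|+|\tilde f| .
\end{align*}
Thanks to the term $2\ga\mathcal E$, identity \eqref{energy} bounds $i,j,c$ in $L^2\cap L^\infty$ and $D$ in $L^2$. The equations then bound $\dot i,\dot j,\dot c$ in $L^2$. We integrate the equation for $v$ in \eqref{veq}, and its $z$ derivative, along characteristics, using the damping $\ga$. This gives
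$$\sup\omega+\|\omega_1\|_{L^2(0,T)}\le C_\theta .$$
By construction, $\|U\|_{W^{1,\infty}}\le C_\theta\omega$ and $\|\na U\|_{L^2}^2\le C_\theta\mathsf N\omega^2$.

We next define a Lipschitz pressure $\Pi$. It is constant on each component of the complement of the channels. Its value is $\Lambda G$ in the left rectangle, and
$$\Lambda(f-\ka_1i),\qquad0,\qquad\Lambda(\ka_2j-\tilde f)$$
to the right of the top, middle and bottom channels. In the top and bottom channels, $\Pi$ is affine in $r$. In the middle channel,
$$\Pi=G(\Lambda-x)-\tfrac12\eta_1(x)\bigl[kcz-(D-2\p c)\mathsf S(x+z)\bigr]-c\,\chi_{\mathsf A}\int_0^z(\sigma-k),$$
where $\eta_1$ cuts off at distance $W$ from the two ends. We have $|\na\Pi|\le C_\theta\omega_1$. For $\phi\in\mathcal V$, the product $(\na\Pi,\phi)$ equals the second line of \eqref{dev}, evaluated at $U$.

Call a point of a channel \emph{good} if it is at distance at least $\ell$ from the side walls, $W$ from the ends, and $1$ from the interfaces. At the good points of the middle channel, the equation $4\p c+kc=D$ gives
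$$\begin{array}{lll}
\text{in }\mathsf A:&\frac r{r_0}U=(v,c),&-\na\Pi=(\p\bar v+D,\ \p c+\sigma c),\\[3pt]
\text{outside }\mathsf A:&\frac r{r_0}U=(\bar v+2c,-c),&-\na\Pi=(\p(\bar v+2c),\ -\p c).
\end{array}$$
By \eqref{veq}, these are exact solutions of the planar Euler equations with friction $\mu$. The equations for $i$ and $j$ give the same property in the other two channels.

Therefore the residual
$$\mathcal R=\p_tU+U\cdot\na U+\mu U+\na\Pi$$
is at most $C_\theta\omega_1\Lambda/r_0$ at good points. It is at most $C_\theta\omega_1$ in the rest of the channels. Outside the channels, it is controlled by the carriers. Altogether,
$$\|\mathcal R\|_{L^2}^2\le C_\theta\,\varepsilon\,\mathsf N\omega_1^2,\qquad\varepsilon=\frac1\ell+\frac\ell W+\frac{W\log\Lambda}\Lambda .$$

The difference $w=u-U$ satisfies
$$\frac12\frac d{dt}\|w\|^2+\nu\|\na w\|^2+\ga\|w\|^2\le-(\mathcal R,w)-\nu(\na U,\na w)-(w\cdot\na U,w).$$
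Young's inequality gives
$$\frac d{dt}\|w\|^2+\ga\|w\|^2\le C_\theta\,\omega^2\|w\|^2+C_\theta(\varepsilon+\nu)\mathsf N\omega_1^2 .$$
By Gronwall's lemma, $\int_0^T\|w\|^2\le C_\theta(\varepsilon+\nu)\mathsf N$. We conclude by \eqref{flux}, choosing in turn $\ell$, $W$, $\Lambda$ large and $\nu$ small.
\end{proof}

The parameters $\ell,W,\Lambda,\nu$ are fixed from now on.

\section{Construction of the domain}\label{s6}

\subsection{Replacing the friction by obstacles}
Let $\mathcal F$ be a countable family of smooth fields that vanish near $\p\cD$ and span a dense subspace of $\mathcal V$. We take it to consist of $\Psi_I$, $\Psi_J$, the initial value $U(0)$ of stage $0$, and compactly supported fields. The next lemma is the axisymmetric form of the construction of Cioranescu and Murat \cite{CM} and of Allaire \cite{Al}.

\begin{lem}\label{holes}
For $p\in\mathbb N$, there is a finite union $F_p$ of disjoint closed discs in $\cD_{<p}:=\cD\cap\{r<p\}$ with the following property. For each $\phi\in\mathcal F$, there are smooth symmetric solenoidal fields $\phi^p$ that vanish near $F_p\cup\p\cD$ and equal $\phi$ for $r>p$. They are bounded in $H^1$ and converge to $\phi$ in $L^2$. Moreover,
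$$\bigl|\nu(\na w,\na(\phi^p-\phi))-(\mu w,\phi)_{\cD_{<p}}\bigr|\le o(1)\|w\|_{H^1(\cD_{<p})}\qquad(p\to\infty),$$
uniformly over symmetric solenoidal $w$ that vanish on $F_p$.
\end{lem}

\begin{proof}
By a diagonal argument, it is enough to fix $p$ and $\phi=r^{-1}\na^\perp\chi$, and to let a mesh size $\epsilon$ tend to zero.

Take the squares of an $\epsilon$-grid that are contained in $\cD_{<p}$, with centers $x_\alpha$. At $x_\alpha$, place a disc of radius $a_\alpha=\epsilon e^{-L_\alpha}$, where
$$L_\alpha=\frac{4\pi\nu}{\mu(x_\alpha)\epsilon^2}.$$
Write $d=|x-x_\alpha|$. Choose a smooth radial function $\eta_\alpha$ equal to $1$ for $d\le3a_\alpha/2$, to $L_\alpha^{-1}\log(\epsilon/d)$ for $2a_\alpha\le d\le\epsilon/4$, and to $0$ for $d\ge\epsilon/2$. We may require $|\na^q\eta_\alpha|\le C_qL_\alpha^{-1}d^{-q}$ for $q\ge1$. Set
$$\phi^p=r^{-1}\na^\perp\Bigl(\chi-\sum_\alpha\eta_\alpha\,(\chi-\chi(x_\alpha))\Bigr).$$

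By Taylor's formula, $\phi-\phi^p=\sum_\alpha W_\alpha+o(1)$ in $H^1$. Here $W_\alpha=\na^\perp(\eta_\alpha l_\alpha)$, and $l_\alpha$ is the affine function with $l_\alpha(x_\alpha)=0$ and $\na^\perp l_\alpha=\phi(x_\alpha)$. The sum tends to zero in $L^2$. Its gradient tends to zero in $L^{3/2}$, and the limit of its squared $L^2$ norm is at most $C\int\mu|\phi|^2$. Hence, up to an error $o(1)\|w\|_{H^1}$, we may compute with the planar Dirichlet form, tested against the planar solenoidal field $rw$.

For $2a_\alpha<d<\epsilon/4$, the field $W_\alpha$ is, up to a constant, the planar Stokeslet with force $4\pi\nu\phi(x_\alpha)/L_\alpha$. After cutting off its pressure, we get
$$-\nu\Delta W_\alpha+\na\pi_\alpha=f_\alpha^{\rm in}+f_\alpha^{\rm out}.$$
The first term is $O(L_\alpha^{-1}a_\alpha^{-2})$ and is supported in $\{d\le2a_\alpha\}$. The second is $O(L_\alpha^{-1}\epsilon^{-2})$, is supported in the square, and has integral $-\epsilon^2(\mu\phi)(x_\alpha)$.

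Since $w$ vanishes on the disc, Poincar\'e's inequality bounds the contribution of $f_\alpha^{\rm in}$ by $CL_\alpha^{-1}\|w\|_{H^1({\rm square})}$. Replacing $rw$ by its mean over the square in the contribution of $f_\alpha^{\rm out}$ causes an error of the same size. These errors add up to $O(\epsilon)\|w\|_{H^1}$. What remains is a Riemann sum for $(\mu w,\phi)_{\cD_{<p}}$.
\end{proof}

\subsection{Assembling the stages}
Let $\varsigma\in\{0,1\}$. Given integers $p_n$, $n\ge0$, and large radii $S_n$, $n\ge-1$, stage $n$ is the set
$$\theta^n(\cD\setminus F_{p_n})-\varsigma ne_z,$$
with $O_1,O_2$ cut at $r=S_{n-1}$ and $O_3,O_4$ cut at $r=S_n$. The stages are disjoint and ordered from top to bottom. In particular, the outlets $O_3,O_4$ of stage $n$ and $O_1,O_2$ of stage $n+1$ are consecutive.

In the band spanned by the prolongations of these four outlets, at $r=S_n+O(\sqrt{S_n})$, we place a translate of $\epsilon_n\cT\cap B_1$ or of its mirror image. Here $B_1$ is the unit disc, and $\epsilon_n$ is determined by
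\begin{equation}\label{size}
\frac\nu{S_n\epsilon_n^2}\,R^\cT=\frac\Lambda{r_0W}\,\theta^{-3n-1}R .
\end{equation}
We join its four sectors to the four outlets by disjoint smooth corridors in the same band. We do this so that the wall $\Gamma_J$ of stage $n$ continues into $\Gamma_1$, and the wall $\Gamma_I$ of stage $n+1$ continues into $\Gamma_2$. Each corridor has length $O(\sqrt{S_n})$ and contains a strip of fixed width and bounded curvature. A unit flux can therefore be carried along it by a field of $H^1$ norm $O(S_n^{-1/4})$. These constants may depend on $n$. Finally, the outlets $O_1,O_2$ of stage $0$ are joined to each other by such a corridor. This defines $\Omega$.

For $\varsigma=1$ the construction is locally finite, so $\p\Omega$ is smooth and $\overline\Omega$ does not meet the axis. For $\varsigma=0$ the pieces accumulate only on $\{z=0\}$, and $\Omega\subset\{0<z<C\sqrt r\}$. The domain $\Omega_N$ is obtained by keeping the stages and junctions with index at most $N$, and closing the two unused sectors outside the unit disc.

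The initial velocity $u_0$ is the field $U(0)^{p_0}$ of Lemma \ref{holes}, continued through the corridor that closes stage $0$. It belongs to $C_c^\infty(\Omega)$, and it is supported in stage $0$ and that corridor. For $p_0$ and $S_{-1}$ large, $\|u_0\|_{L^2}^2\le\|U(0)\|_{L^2}^2+1$.

Let $u=r^{-1}\na^\perp\psi$ be the solution on $[0,T_0]$. The outer walls and the partitions of all stages belong to one component of the complement of the domain. We normalize $\psi$ to vanish there. We define $I_n$ and $J_n$ so that $\psi$ takes the values $\theta^nr_0WI_n$ and $\theta^nr_0WJ_n$ on the walls $\Gamma_I$ and $\Gamma_J$ of stage $n$. In $\Omega_N$, we set $I_n=J_n=0$ for $n>N$.

Poincar\'e's inequality in the top channel of stage $n$ gives \eqref{lower}. Let $R[\cdot,\cdot]$ be the quadratic form of $R$. Poincar\'e's inequality in the junctions and \eqref{size} give
\begin{equation}\label{diss}
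\sum_n\theta^{-n-1}\int_0^{T_0}R[J_n,\theta I_{n+1}]\,dt\le C\int_0^{T_0}\|u\|_{H^1}^2\,dt\le C' .
\end{equation}
By the energy equality, $C'$ does not depend on the numbers $p_n,S_n$.

\subsection{Decoupling}
\begin{lem}\label{decouple}
For each $n$, there are $p_n$ and $S_n^*$ such that the following holds whenever $S_{n-1},S_n\ge S_n^*$, whatever the other parameters of the domain are. For every $T\le T_0$, in the $n$-th clock and with the notation \eqref{inputs},
\begin{equation}\label{passive}
\int\bigl[(\ka_1I_n-f)I_n+(\ka_2J_n-\tilde f)J_n\bigr]\le\theta^8+C\mathbf 1_{n=0},
\end{equation}
where the integral extends up to the time $T$ and $C$ is absolute. If in addition $\|f\|_n+\|\tilde f\|_n\le\theta^{-2}$, then
$$\|I_n-i_n\|_n+\|J_n-j_n\|_n\le\theta^3.$$
\end{lem}

\begin{proof}
Suppose the lemma fails for some $n$. Then there is a sequence of counterexamples $u_p$, with $p_n=p\to\infty$ and with $S_{n-1},S_n\to\infty$ as fast as we like. We translate, and use \eqref{scaling} with $l=\theta^n$. Since $n$ is fixed, the $u_p$ are bounded in $L^\infty L^2\cap L^2H^1$ on a fixed time interval. By \eqref{diss}, the sources $f_p,\tilde f_p$ are bounded in $L^2$.

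Along a subsequence, the sources converge weakly to some $f,\tilde f$. The restrictions of $u_p$ to $\cD$ converge weakly, locally in space, to some $u\in L^\infty L^2\cap L^2\mathcal V$. We show that $u$ solves \eqref{dev}.

Let $\phi\in\mathcal F$. We continue $\phi^p$ to a test field $\hat\phi$ on the whole domain. Its fluxes are carried along the corridors. In the two adjacent junctions, we use the rescaled stream functions $\chi_2$ (upstream) and $\chi_1$ (downstream), multiplied by the corresponding fluxes. We first replace $\chi_1,\chi_2$ by elements of the dense set described in Section \ref{s4}, with an error $o(1)$ in $\mathcal X$. Then $\hat\phi$ does not enter the neighboring stages.

Outside $\cD_{<p}$, the field $\hat\phi$ is bounded in $H^1$ and tends to zero in $L^2$. In the junctions, this follows from \eqref{size} and from $\int_{|x|<1/\epsilon}|\na\chi_l|^2=o(\epsilon^{-2})$. Outside $\cD_{<p}$ and the junctions, it tends to zero in $H^1$.

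In a junction, the weight $r$ is constant up to a factor $1+o(1)$. We rescale the stream function of $u_p$, and cut it off in the outer half of the disc so as to obtain an element of $\mathcal X$. The tails of $\na^2\chi_l$ tend to zero in $L^2$. Hence \eqref{res} and \eqref{size} show that the junctions contribute
$$\mathsf N\bigl[(\ka_1I_n-f_p)I(\phi)+(\ka_2J_n-\tilde f_p)J(\phi)\bigr]+o(1)\|u_p\|_{H^1}$$
to $\nu(\na u_p,\na\hat\phi)$. By Lemma \ref{holes}, the remaining part converges weakly in time to $\nu(\na u,\na\phi)+(\mu u,\phi)$.

By the equation and \eqref{lady}, $(u_p,\hat\phi)$ is bounded in $H^1$ in time. So it converges uniformly along a subsequence. These pairings separate the elements of $\mathcal V$. Rellich's theorem and the Aubin-Lions argument then give $u_p\to u$ strongly in $L^2_tL^2_{\rm loc}$, and hence in $L^2_tL^4_{\rm loc}$. Since $\na\phi^p\rightharpoonup\na\phi$ in $L^2$, we can pass to the limit in $(u_p\otimes u_p,\na\hat\phi)$ on bounded sets. By \eqref{lady}, the region $\{r>\varrho\}$ contributes $O(\varrho^{-1/2})$. Thus $u$ solves \eqref{dev} with initial value $U(0)$.

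By \eqref{flux}, the fluxes $I_n,J_n$ converge strongly in $L^2$ to $I(u),J(u)$. We may assume that the terminal times converge. The left-hand side of \eqref{passive} then converges. By the energy equality for \eqref{dev}, its limit is at most $\|U(0)\|^2/(2\mathsf N)$. So \eqref{passive} holds for large $p$.

Finally, the bound $\theta^{-2}$ on the sources passes to the weak limit, and the solutions of \eqref{model} converge uniformly. Proposition \ref{device} gives the second assertion for large $p$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{real}}
We take $p_n$ from Lemma \ref{decouple}, and $S_n\ge\max(S_n^*,S_{n+1}^*)$. It remains to check admissibility.

Write \eqref{passive} for a stage $n'\ge n$ in the $n$-th clock, and multiply it by $\theta^{n'-n}$. When we add two consecutive inequalities, the terms that belong to junction $n'$ combine into
$$\theta^{n-n'-1}\int R[J_{n'},\theta I_{n'+1}]\ge0 .$$
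By \eqref{diss}, the uncombined terms at the end of a partial sum tend to zero. In $\Omega_N$ the sum is finite, and its last term is nonnegative.

Summing over $n'\ge n+1$, we get
$$\int\bigl(\theta R_{22}I_{n+1}^2+R_{12}J_nI_{n+1}\bigr)\le2\theta^9 .$$
This implies \eqref{adm1}.

Summing over $n'\ge n$, and assuming that $n=0$ or $\|J_{n-1}\|_{n-1}\le1$, we get
$$\theta^{-1}\int R[J_n,\theta I_{n+1}]\le\int(f-\ka_1I_n)I_n+C\le C\theta^{-2}.$$
Hence $\|f\|_n+\|\tilde f\|_n\le C\theta^{-3/2}\le\theta^{-2}$. Lemma \ref{decouple} now gives \eqref{adm2}. \qed

\section{Heavy fluid in place of the walls}\label{s7}

We prove Theorem \ref{thm2}, with the same $u_0$ and $T_0$. By Lemma \ref{local}, the solution $U$ of $(NS)$ in $\Omega_N$ is global. By Propositions \ref{cascade} and \ref{real}, we can fix $N$ so that
$$\sup_{[0,T_0]}\|\na U\|_{L^2}>K_0 .$$

Extend $U$ by zero, and let $d(x)=\operatorname{dist}(x,\R^3\setminus\Omega_N)$. Since $\Omega_N$ is smooth and bounded, the $L^q$ theory of \cite{GM} applies. With $q>6$, it shows that $U$ is bounded in $W^{2,q}(\Omega_N)$ and that $\|\p_tU(t)\|_{W^{1,\infty}}\le Ct^{-3/4}$. Consequently,
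$$|U|\le Cd,\qquad|\p_tU+U\cdot\na U|\le Ct^{-3/4}d .$$
In $\R^3$, the field $U$ solves $(NS)$ up to a surface force on $\p\Omega_N$, whose density $\Sigma$ belongs to $L^2((0,T_0)\times\p\Omega_N)$.

Let $E=\{x:0<\operatorname{dist}(x,\Omega_N)<1\}$, and take $\rho_0=1+K\chi_K$. Here $\chi_K\in C_c^\infty(E)$ is axisymmetric, $0\le\chi_K\le1$, and $\chi_K=1$ outside a subset of $E$ whose measure tends to zero as $K\to\infty$. Suppose that for every $K$ there is a solution $(\rho,u)$ on $[0,T_0]$ with $\|\na u\|_{L^2}\le K_0$.

By the energy equality, $\int\rho|u|^2\le C$. So the particles that start in $\{\chi_K=1\}$ have velocities and displacements $O(K^{-1/2})$ in $L^2$. The flow preserves volume, so at each time these particles fill $E$ up to a set of measure $o(1)$. Since $u$ is bounded in $L^6$, it follows that $u\to0$ in $L^\infty_tL^2(E)$. By interpolation with the $H^1$ bound, $u\to0$ in $L^\infty_tL^2(\p\Omega_N)$.

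Set $w=u-U$ and
$$Y=\int\rho|w|^2+\int(\rho-1)d^2 .$$
Then $Y(0)=0$. The relative energy identity gives
\begin{align*}
\frac12\frac d{dt}\int\rho|w|^2+\nu\int|\na w|^2\le{}&C\int\rho|w|^2+Ct^{-3/4}\int(\rho-1)d\,|w|\\
&+\int_{\p\Omega_N}|\Sigma|\,|u| .
\end{align*}
The transport equation gives
$$\frac d{dt}\int(\rho-1)d^2\le2\int(\rho-1)d\,(|w|+Cd)\le CY .$$
By Gronwall's lemma, $\sup_{[0,T_0]}Y\to0$ as $K\to\infty$. Thus $u\to U$ in $C([0,T_0];L^2)$. Weak lower semicontinuity yields $\sup_{[0,T_0]}\|\na U\|_{L^2}\le K_0$, which contradicts the choice of $N$. \qed

\end{document}
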